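# Robust decompositions and Latin squares: complete Latin squares exist for all large orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Latin square is complete if every ordered pair of distinct symbols occurs in two horizontally adjacent cells and in two vertically adjacent cells. The existence problem goes back to Williams (1949), and for odd prime orders even the horizontal condition has remained open. We show that complete Latin squares exist for all large orders. More generally, for fixed $k$ and large $n$ we construct a Latin square of order $n$ in which no ordered pair is repeated at any displacement of length at most $k$. This also gives Tuscan-$k$ squares of all large orders. The proof adapts the robust decomposition method which Kühn and Osthus developed for Kelly's conjecture.

## 1. Introduction

### 1.1. Complete Latin squares

A Latin square of order $n$ is *row-complete* if every ordered pair of distinct symbols occurs in two horizontally adjacent cells. It is *complete* if its transpose is row-complete too. The rows of a row-complete square decompose the complete digraph into Hamilton paths, in such a way that every vertex takes every position once. Without the condition on positions, such decompositions exist for all $n\ne3,5$ by a theorem of Tillson [17].

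Williams [18] constructed row-complete squares of every even order and used them to design experiments. Gordon [8] showed that each sequenceable group gives a complete square. However, no nontrivial abelian group of odd order is sequenceable, and there is no row-complete square of order 3, 5 or 7. Archdeacon, Dinitz, Stinson and Tillson [1] found row-complete squares of orders 9 and 15, and Higham [9] obtained all composite orders.

Ollis and Tripp [16] constructed complete squares of every order for which there is a non-abelian group. Müyesser and Pokrovskiy [14] proved that all large non-abelian groups are sequenceable. These results leave infinitely many orders open (see the survey [15]). In particular, to our knowledge no row-complete square of odd prime order was known. We solve both existence problems for large orders.

**Theorem 1.1.** *There is $n_0$ such that a complete Latin square of order $n$ exists for every $n\ge n_0$. In particular, row-complete Latin squares exist for all sufficiently large prime orders.*

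We do not compute $n_0$, so small primes such as 11 remain open.

### 1.2. Short displacements

Our method is not restricted to adjacent cells. Write $\|d\|=\max\{|d_1|,|d_2|\}$ for $d\in\mathbb Z^2$.

**Theorem 1.2.** *For every $k$ there is $n_0$ such that for all $n\ge n_0$ there is a Latin square $L$ of order $n$ with the following property. For each $d\in\mathbb Z^2$ with $0<\|d\|\le k$, the ordered pairs $(L(x),L(x+d))$, taken over all cells $x$ for which $x+d$ is a cell, are distinct and consist of distinct symbols.*

There are $n(n-1)$ pairs of horizontally adjacent cells, and as many vertical ones. So the case $k=1$ implies Theorem 1.1.

### 1.3. Further applications

A *Tuscan-$k$ square*, introduced by Golomb and Taylor [7], is an $n\times n$ array whose rows are permutations, such that for each $i\le k$ no ordered pair of symbols occurs twice at horizontal distance $i$. They exist when $n+1$ is prime and, for $k=2$, for some further even orders [5]. We know of no earlier Tuscan-2 square of odd order $n>1$. Theorem 1.2 gives the following.

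**Corollary 1.3.** *For every $k$, Latin Tuscan-$k$ squares exist for all sufficiently large orders.*

## 2. A brief outline of the argument

### 2.1. The general approach

Kühn and Osthus [13] first set aside a sparse *robustly decomposable* digraph. They then decompose almost all of the remaining edges, and replace the leftover by one with more structure. This new leftover is absorbed by switching edges inside the digraph set aside. We follow the same plan, although we use none of their theorems.

We regard a filling of the array as using the edges of several bipartite graphs: row–symbol pairs, column–symbol pairs, and ordered pairs of symbols at each displacement. We call these edges *resources*. The aim is to use each resource once.

### 2.2. The main steps

In Section 4 we are given a sparse set $X$ of resources and find a sparse set $Z$ with the following property. For every $Y\subseteq X$ with prescribed degrees, $Y\cup Z$ decomposes into perfect matchings of a fixed list of small blocks. This is our robustly decomposable graph.

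In Section 5 we plant a gadget in the array for each block. By permuting its symbols, the gadget can use any perfect matching of its block without affecting any other resource. These gadgets form the absorber.

In Section 6 we fill almost all other cells. In Section 7 we use some spare cells to move the leftover into $X$, and then absorb it.

Several ingredients have precedents. Absorbers for all admissible subsets of a reserve, and the simulation of edges by small gadgets, appear in the refined absorption method of Delcourt and Postle [3]. Bowtell and Montgomery [2] use networks of switchers to decompose random Latin squares into transversals. Lemma 6.1 is a form of the regularity boosting of Glock, Kühn, Lo and Osthus [6]. The general theory of designs [6, 12] does not seem to apply directly, since the adjacency conditions link all cells of the array together.

## 3. Notation and tools

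### 3.1. Resources and lines

Fix $k$ and let $n$ be large. Constants implicit in $O(\cdot)$ and in $\operatorname{polylog}n=(\log n)^{O(1)}$ depend only on $k$. Let $N_k=\{d\in\mathbb Z^2:0<\|d\|\le k\}$ and $K=|N_k|+2$. Let $D$ consist of those $d\in N_k$ whose first nonzero coordinate is positive. Throughout, $p=n^{-\alpha}$, where $0<\alpha\le1/(8K)$ will be fixed in Section 7.

Rows, columns and symbols are three disjoint copies of $\mathbb Z_n$, whose elements we call *points*. Distances between cells are measured by $\|\cdot\|$ on the torus $\mathbb Z_n^2$. The rows and columns $-k,\dots,k$ are the *border lines*. A cell is *inner* if it lies in no border line.

For $d\in D$, let $E_d$ consist of all pairs $(x,x+d)$, except those with $x$ in row $-1$ (if $d_1>0$) or in column $-1$ (if $d_1=0$). Numbering rows and columns $0,\dots,n-1$, we see that $E_d$ contains every pair which does not wrap around the torus. It also contains every pair at displacement $d$ involving an inner cell.

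The *resource graphs* are the complete bipartite graphs $H_{\rm row}$ (rows against symbols) and $H_{\rm col}$ (columns against symbols), and for each $d\in D$ the bipartite graph $H_d$ of ordered pairs of distinct symbols. Their edges are *resources*.

A *filling* $L$ assigns symbols to some cells. Each cell has a row *slot* and a column slot, and each pair in $E_d$ is a slot. A slot whose cells are filled *uses* the corresponding resource. The filling is *proper* if no pair in any $E_d$ has equal symbols and no resource is used twice. To prove Theorem 1.2 it suffices to find a proper filling of all cells.

A filling is *strongly proper* if no symbol repeats in a row or column and, for each $d\in N_{2k}$, the pairs $(L(x),L(x+d))$ on the torus are distinct and consist of distinct symbols.

The *lines* of an inner cell $x$ are its row, its column, and the pairs $(d,L(x+d))$ for those $d\in N_k$ such that $x+d$ is filled. So there are $K$ *types* of lines. Writing $s$ into $x$ uses one resource $[\ell,s]$ for each line $\ell$ of $x$, and this resource depends only on $\ell$ and $s$. Every resource has the form $[\ell,s]$ in one or two ways.

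The following holds because the first cells of the pairs omitted from $E_d$ form a border line, as do the second cells.

**Observation 3.1.** *Suppose that each border line contains every symbol once, and that each symbol $s$ occurs $n-m(s)$ times in the filling.*

1. *Suppose the filling is proper. Then the number of unused resources at a row or column is its number of empty cells. At a symbol $s$ it is $m(s)$ in $H_{\rm row}$ and $H_{\rm col}$. In $H_d$, it is $m(s)$ plus the number of empty cells with line $(-d,s)$ if $s$ is the first entry, or with line $(d,s)$ if $s$ is the second entry.*
2. *If all cells are filled, no pair in any $E_d$ has equal symbols, and $m\equiv0$, then the used resources, counted with multiplicity, have the same degrees as the resource graphs.*

### 3.2. Matchings and flows

We use Chernoff bounds freely. We also need a theorem of Ehard, Glock and Joos [4, Theorem 1.2], in the form quoted in [11].

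**Theorem 3.2.** *Let $0<\delta<1$, $r\ge2$ and $\xi=\delta/(50r^2)$, and let $\Delta$ be sufficiently large. Let $\mathcal H$ be an $r$-uniform hypergraph with maximum degree at most $\Delta$, maximum codegree at most $\Delta^{1-\delta}$ and at most $\exp(\Delta^{\xi^2})$ edges. Consider at most $\exp(\Delta^{\xi^2})$ non-negative weight functions $\omega$ on its edges, each with $\omega(\mathcal H)\ge\Delta^{1+\delta}\max\omega$. Then there is a matching $\mathcal M$ such that $\omega(\mathcal M)=(1\pm\Delta^{-\xi})\omega(\mathcal H)/\Delta$ for all these $\omega$.*

On every finite set $S$ there is a multigraph $\Gamma_S$ of maximum degree $O(1)$ in which at least $\min\{|U|,|S\setminus U|\}$ edges leave each $U\subseteq S$ (take an expander [10] and repeat its edges). Orient it arbitrarily, and identify points with unit vectors. The max-flow min-cut theorem gives the following.

**Proposition 3.3.** *Let $h\in\mathbb N$. Every vector in $\mathbb Z^S$ with sum zero and entries of absolute value at most $h$ equals $\sum_{uv\in\Gamma_S}\varphi(uv)(u-v)$ for some integer flow $\varphi$ with $|\varphi|\le h$.*

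### 3.3. Choosing points in general position

Two rows, or two columns, are *close* if their distance is at most $4k$. A symbol is close only to itself. Two pairs of distinct points are close if their points can be matched up into close ones.

**Lemma 3.4.** *Suppose $z^3\gamma=o(1)$ and $\gamma n\ge1$. Let $G$ be a graph on the points with maximum degree at most $\gamma n$. Let $R_1,R_2,\dots$ be nonempty sets of at most $z$ points, called roots, with each point in at most $\gamma n$ of these sets. Then each $R_i$ can be extended to a set $V_i$, by adding at most $z$ new points of prescribed kinds, so that:*

- *(G1) no new point of $V_i$ is a border line or is close to another point of $V_i$;*
- *(G2) no pair in $V_i$ containing a new point is close to an edge of $G$, or to a pair in some $V_j$ with $j<i$;*
- *(G3) each point lies in $O(z\gamma n)$ of the $V_i$.*

**Proof.** Choose the new points one at a time, avoiding those already chosen at least $30z\gamma n$ times. There are at most $3\gamma n^2$ sets, so this excludes at most $n/10$ points. It also ensures (G3). Each of the at most $2z$ points already in $V_i$ excludes $O(z^2\gamma n)$ further points through (G1) and (G2), and there are $O(1)$ border lines. So a choice is always available. ∎

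## 4. Robustly decomposable graphs

Let $H$ be a resource graph with its border lines deleted. Write $A$ for its class of rows, columns or first entries, and $B$ for the other class. We identify edge sets with $A\times B$ matrices. A matrix is *balanced* if all its row and column sums are zero.

A *switch* is a matrix $(a-a')\otimes(b-b')$, where $a\ne a'$, $b\ne b'$ and all four *corners* $(a,b),(a,b'),(a',b),(a',b')$ are edges of $H$. Switches are balanced.

**Lemma 4.1.** *Let $X\subseteq H$ have maximum degree $O(pn)$. There is a multiset $\mathcal Q$ of switches such that:*

1. *each resource is a corner of at most $\operatorname{polylog}n$ of them, and each point lies in at most $\sqrt p\,n\operatorname{polylog}n$ of them;*
2. *every balanced $\{0,\pm1\}$-matrix $M$ supported on $X$ is the sum of a submultiset of $\mathcal Q$.*

**Proof.** Fix $A^*\subseteq A$ and $B^*\subseteq B$ of size $m=\lceil\sqrt p\,n\rceil$ with no point in common. Put $\lambda=\lceil\log n\rceil$. We choose three groups of switches, independently of $M$, and include each switch with both signs.

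*Step 1.* For $a\in A$, let $N(a)$ be its neighbourhood in $X$. Choose $\rho(a)$ uniformly at random from the points of $A^*$ outside $N(a)\cup\{a\}$. Let $X'$ be the multigraph with an edge $(\rho(a),b)$ for each $(a,b)\in X$. With high probability, each point has $O(1/\sqrt p)$ preimages and each edge of $X'$ has multiplicity at most $\lambda$. Fix such a $\rho$. Then $X'$ has degrees $O(\sqrt p\,n)$ in $A^*$ and $O(pn)$ in $B$.

Include $(a-\rho(a))\otimes(b-b')$ for every $a$ and every $bb'\in\Gamma_{N(a)}$. By Proposition 3.3, $(a-\rho(a))\otimes M(a,\cdot)$ is a sum of some of these. Subtracting this for all $a$ leaves a balanced matrix $M'$, supported on $X'$, with $|M'|\le\lambda$.

*Step 2.* Let $N'(b)$ be the neighbourhood of $b\in B$ in $X'$. Choose $\sigma(b)\in B^*\setminus\{b\}$ uniformly at random. With high probability each point has $O(1/\sqrt p)$ preimages, and for all $a\in A^*$ and $b^*\in B^*$ at most $\lambda$ neighbours of $a$ in $X'$ are mapped to $b^*$. (The expected number is $O(1)$.) Fix such a $\sigma$.

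Include $\lambda$ copies of $(a-a')\otimes(b-\sigma(b))$ for every $b$ and every $aa'\in\Gamma_{N'(b)}$. As in Step 1, these reduce $M'$ to a balanced matrix $M''$ on $A^*\times B^*$ with $|M''|\le h:=\lambda^2$.

*Step 3.* Include $2h$ copies of $(a-a')\otimes(b-b')$ for all $aa'\in\Gamma_{A^*}$ and $bb'\in\Gamma_{B^*}$. For each $b\in B^*$, represent the column $M''(\cdot,b)$ by a flow $\varphi_b$ on $\Gamma_{A^*}$ with $|\varphi_b|\le h$. As $M''$ is balanced, $\Phi=\sum_b\varphi_b$ is a circulation, and $|\Phi|\le mh$.

By the integrality of flows, $\Phi/m$ can be rounded up or down on each edge to give an integer circulation $\psi$. Then $|\psi|\le h$ and $|\Phi-\psi|\le(m-1)h$. Repeating this, we write $\Phi=\sum_b\psi_b$, where each $\psi_b$ is an integer circulation with $|\psi_b|\le h$.

The flow $\varphi_b-\psi_b$ still represents $M''(\cdot,b)$. Moreover, for each $e\in\Gamma_{A^*}$, the vector $(\varphi_b(e)-\psi_b(e))_{b\in B^*}$ has sum zero and entries of absolute value at most $2h$. Applying Proposition 3.3 to these vectors expresses $M''$ as a sum of the switches just included.

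This proves (2). The bounds on degrees, multiplicities and preimages give (1). ∎

A *block* is a pair $(A',B')$, where $A'\subseteq A$ and $B'\subseteq B$ have equal size and no point in common.

**Lemma 4.2.** *Let $X_0\subseteq X\subseteq H$. Let $G$ be a graph on the points, of maximum degree $O(pn)$, which joins the two ends of each edge of $X$. Then there are $Z\subseteq H$ and blocks $(A_i,B_i)$, $i\in I$, such that:*

1. *no edge of $Z$ is close to an edge of $G$;*
2. *each block has size at most $\operatorname{polylog}n$, and each point lies in at most $\sqrt p\,n\operatorname{polylog}n$ blocks and edges of $Z$;*
3. *if $Y\subseteq X$ has the same degrees as $X_0$, then $Y\cup Z$ decomposes into matchings $M_i$, $i\in I$, where $M_i$ is a perfect matching between $A_i$ and $B_i$.*

**Proof.** Take $\mathcal Q$ from Lemma 4.1. Apply Lemma 3.4 with one root set for each $Q\in\mathcal Q$, consisting of its four points. For each corner $e=(a,b)$ of $Q$, choose two new points $a'\in A$ and $b'\in B$. They define a *wire*, which has a *long half* $\{(a,b'),(a',b)\}$ and a *short half* $\{(a',b')\}$. Exchanging the short half for the long half increases the degrees of $a$ and $b$ by one, and changes no other degree.

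We form a *gate* for each $Q\in\mathcal Q$, consisting of its four wires. We also form a gate for each resource $e$ which is a corner or lies in $X$. It consists of all wires belonging to $e$, together with $e$ itself if $e\in X$. So every wire lies in two gates. By (G1) and (G2), the wires are edge-disjoint and the vertices of each gate form a block.

Given $Y$, choose $\mathcal Q_Y\subseteq\mathcal Q$ with sum $Y-X_0$, where we take $\mathcal Q_{X_0}=\emptyset$. We distribute the edges among the gates as follows. If $Q\in\mathcal Q_Y$, its gate takes the long halves at its positive corners and the short halves at its negative corners. If $Q\notin\mathcal Q_Y$, it does the opposite. The gate of $e$ takes the remaining halves of its wires, and takes $e$ if $e\in Y$.

The degrees of the graph taken by a gate do not depend on $Y$. For the gate of $Q$, this holds because $Q$ is balanced. For the gate of $e$, compared with the case $Y=X_0$, the degree of each end of $e$ changes by
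$$Y(e)-X_0(e)-\sum_{Q\in\mathcal Q_Y}Q(e)=0.$$

We now make these graphs regular. Suppose a gate has $h$ vertices on each side. The total deficiency from degree $h$ is the same on both sides, so we can match up the units of deficiency. For each matched pair $a,b$, add a copy of $K_{h,h}$ minus an edge $(a',b')$ on new points, together with the edges $(a,b')$ and $(a',b)$. Choose the new points by Lemma 3.4, with the vertices of the gate as roots, after adding all wires to $G$.

Let $Z$ consist of all wires and all added edges. For every $Y$, the graph taken by a gate, together with its added edges, is $h$-regular and bipartite. By König's theorem it splits into $h$ perfect matchings. So we list the vertex set of the enlarged gate $h$ times as a block. This gives (3). Finally, (1) follows from (G2), and (2) follows from (G3) and Lemma 4.1. ∎

## 5. Constructing the absorber

A *patch* is an inner cell, its *centre*, together with all cells within distance $k$ of it, all filled. Its points are the row and column of its centre and the symbols it contains. Only the symbols in centres will ever be changed.

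### 5.1. Spare patches

The *marks* of a patch are the $K$ lines of its centre and the initial symbol of its centre.

**Lemma 5.1.** *There are a family of spare patches and a set $X_0$ of resources with the following properties.*

- *(S1) The patches form a strongly proper filling, and their centres are at distance more than $4k$. Each point belongs to $O(pn)$ patches. Two patches have at most one common mark.*
- *(S2) $X_0$ has maximum degree $O(pn)$ and avoids the border lines. No patch uses a resource in $X_0$, even if we count all pairs of cells on the torus as slots.*
- *(S3) For any at most $K$ non-border lines of distinct types, there are at least $p^Kn/2$ symbols $s$ such that $[\ell,s]\in X_0$ for each of these lines $\ell$.*
- *(S4) Let $\ell$ be a non-border line or a symbol, and let $s$ be a symbol not occurring in $\ell$. Then at least $p^{K+1}n/2$ patches have mark $\ell$ and satisfy $[\ell',s]\in X_0$ for all their lines $\ell'\ne\ell$.*

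**Proof.** For each possible mark $\ell$, create $\lceil pn\rceil$ patches with mark $\ell$. Choose their other points by Lemma 3.4, with one root for each patch. Every pair of points of a patch contains a new point, so (G1)–(G3) give (S1).

Now put each resource which avoids the border lines into $X_0$ independently with probability $p$. Discard the patches which violate (S2). The degree bound and (S3) hold with high probability.

For (S4), consider the patches created for $\ell$. At most one of them contains $s$. Each of the others survives and has the required property with probability at least $p^K(1-O(p))$. These events depend on disjoint sets of resources, so a Chernoff bound and a union bound apply. ∎

Let $X_1$ be the set of resources used by the slots which contain the centre of a spare patch. Put $X=X_0\cup X_1$. This set has maximum degree $O(pn)$ and avoids the border lines.

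### 5.2. Realizing blocks in the array

**Lemma 5.2.** *There is a further family of patches, the absorber, with the following properties.*

- *(A1) Together with the spare patches it forms a strongly proper filling, with $o(n)$ filled cells in each row and column and $o(n)$ occurrences of each symbol. The absorber uses all of $X_0$ and none of $X_1$.*
- *(A2) Suppose $Y\subseteq X$ has the same degrees as $X_0$ in each resource graph. Then the centres of the absorber can be refilled so that it uses $Y$ instead of $X_0$, and otherwise uses the same resources as before, each once.*

**Proof.** Let $G$ join the ends of each resource in $X$, and any two points of the same spare patch. Apply Lemma 4.2 to each resource graph. Then add all the resulting sets $Z$ to $G$.

We construct a gadget for each block $(A_i,B_i)$. Write $A_i=\{a_0,\dots,a_{t-1}\}$. Regard the $a_j$ as lines of one type: rows, columns, or lines $(-d,a_j)$ if the block lies in $H_d$. Number the types $0,\dots,K-1$ so that this is type $0$. Choose a prime $q$ with $\max\{t,K\}<q\le2\max\{t,K\}$.

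For each type $\tau$ and each $y\in\mathbb Z_q$ with $(\tau,y)\ne(0,0)$, choose a new point to serve as a line $\ell_{\tau,y}$ of type $\tau$. We do this for all gadgets at once by Lemma 3.4, with root sets $A_i\cup B_i$.

The gadget has a patch $(j,y)$ for each $0\le j<t$ and $y\in\mathbb Z_q$. Its centre has the lines
$$\ell_{\tau,\,y+\tau j}\qquad(0\le\tau<K),$$
except that patch $(j,0)$ has $a_j$ as its line of type $0$. These lines determine the position of the patch and all its symbols apart from the central one. Note that:

- each new line belongs to exactly one patch $(j,\cdot)$ for every $j$;
- two lines have at most one patch in common, as $q$ is prime;
- the patches $(j,0)$ have no lines in common.

Given a bijection $\pi:A_i\to B_i$, write $\pi(a_j)$ into the centre of each patch $(j,y)$. The centres then use $[\ell,s]$ exactly once for each new line $\ell$ and each $s\in B_i$. This does not depend on $\pi$. The only other resources they use are the pairs $(a_j,\pi(a_j))$. Thus the gadget can use any perfect matching of its block, and nothing else depends on which one it uses.

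Initially, choose the bijections according to the decompositions of $X_0\cup Z$ from Lemma 4.2(3). Replacing these by the decompositions of $Y\cup Z$ gives (A2).

It remains to check (A1). Consider the pairs of points belonging to a common patch. Apart from the pairs $(a_j,\pi(a_j))$, each contains a new point. By the three properties above and by (G1) and (G2), such a pair is not close to any pair from another patch, nor to an edge of $G$. Hence all centres are at distance more than $4k$, and these pairs cause no repetition in a row, in a column, or at a displacement in $N_{2k}$.

The pairs $(a_j,\pi(a_j))$ use each resource of $X_0$ and of the sets $Z$ once, and the spare patches use none of these. So the filling is strongly proper. By (G3), each row, column and symbol is involved in at most $\sqrt p\,n\operatorname{polylog}n=o(n)$ filled cells. ∎

### 5.3. Border lines and walls

Call two empty cells adjacent if their distance is at most $k$, and call the resulting components *tiles*. A filling is *$\varepsilon$-sparse* if it is strongly proper and:

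- all border lines are full, and every other row and column has at most $\varepsilon n$ filled cells;
- every symbol occurs at most $\varepsilon n$ times;
- every tile has at most $w^2$ cells, where $w=\lceil100k/\varepsilon^2\rceil$.

**Lemma 5.3.** *For every sufficiently small fixed $\varepsilon>0$, the filling in (A1) extends to an $\varepsilon$-sparse filling.*

**Proof.** First fill greedily the $O(1)$ empty cells which lie in two border lines. Then fill the border lines one at a time. We describe this for a row.

Consider the bijections from its empty cells to its missing symbols which create no equal symbols within distance $2k$. One exists by Hall's theorem, since each cell and each symbol has only $O(1)$ forbidden partners. Choose one with the fewest violations of strong properness. Suppose that a newly filled cell $x$ is involved in a violation.

We swap $L(x)$ with $L(y)$, for some newly filled $y$ at distance more than $4k$ from $x$. We require that each of these two symbols, in its new position, is not already in that column, differs from all symbols within distance $2k$, and creates no pair already present at the same displacement.

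Only $o(n)$ symbols are excluded at $x$. Also, $L(x)$ is excluded at only $o(n)$ cells $y$. Indeed, it occurs $o(n)$ times, so it has $o(n)$ partners at each displacement, and each partner occurs at most once in each nearby row. So a suitable $y$ exists.

The new pairs at $x$ contain the old symbol of $y$, and vice versa. Neither old symbol was repeated within distance $2k$, so the new pairs are distinct from each other. Thus the swap reduces the number of violations, a contradiction.

Next fill all empty cells $(r,j)$, with $0\le r,j<n$, for which $r+j$ or $r-j$ is congruent to one of $0,\dots,2k$ modulo $w$. These walls separate the remaining cells into tiles of size at most $w^2$. Each non-border row and column will have at most $\varepsilon^2n/3$ filled cells. We fill the walls greedily, avoiding the at most $\varepsilon n$ symbols which already occur at least $\varepsilon n-1$ times. Strong properness excludes only $O(\varepsilon n)$ further symbols at each step. ∎

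## 6. Filling almost all cells

Let $P$ be an $\varepsilon$-sparse filling. A resource is *available* if $P$ does not use it. A slot is *open* if it contains an empty cell. An assignment of symbols to some empty cells is *admissible* if each open slot which it completes uses an available resource. It may use a resource more than once. A *completion* is an admissible assignment to all empty cells.

### 6.1. A fractional solution

In this subsection, implicit constants do not depend on $\varepsilon$.

**Lemma 6.1.** *If $\varepsilon=\varepsilon(k)$ is sufficiently small, there is a probability distribution $\mu$ on completions such that:*

1. *each available resource is used exactly once in expectation;*
2. *each assignment to a set $U$ of empty cells has probability at most $(4/n)^{|U|}$.*

**Proof.** Every admissible assignment extends to a given further cell in $n-O(\varepsilon n)$ ways. Say that $s$ *suits* an empty cell if writing $s$ into that cell alone is admissible. If $s$ does not occur in a non-border row, then it suits all but $O(\varepsilon n)$ cells of that row. This is because $s$ lies in at most $\varepsilon n$ columns, has at most $\varepsilon n$ partners at each displacement, and each partner occurs at most once in each nearby row. The same holds for columns.

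Let $\mu_0$ be the uniform distribution on completions $f$.

**Claim 1.** *If $|U|\le3$, every admissible assignment to $U$ has $\mu_0$-probability $(1+O(\varepsilon))n^{-|U|}$.*

Choose a uniformly random admissible assignment to the empty cells outside $U$. Given all the others, each such cell is uniform on $n-O(\varepsilon n)$ symbols. So a given admissible assignment to $U$ is compatible with the random one with probability $1-O(\varepsilon)$. Its $\mu_0$-probability is proportional to this probability. There are $(1-O(\varepsilon))n^{|U|}$ admissible assignments to $U$, and the claim follows.

Define the *load* of a resource to be its expected number of uses by open slots. By Claim 1, each available resource has load $1+O(\varepsilon)$ under $\mu_0$. For a row or column resource, there are $n-O(\varepsilon n)$ cells which can use it. For a resource in $H_d$, there are $n^2-O(\varepsilon n^2)$ slots with two empty cells which can use it, and only $O(\varepsilon n)$ such slots with one empty cell.

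We now correct this error. Let $\mathcal E$ be the space of real functions $F$ on the available resources, extended by zero to all other pairs, with the following property. The sum of $F$ at each row and column is zero, and the sum at a symbol $s$ has the same value $\delta(s)$ in every resource graph, including on both sides of each $H_d$. Note that $\sum_s\delta(s)=0$ and $|\delta(s)|\le n\|F\|_\infty$.

By Observation 3.1(1), the function $F_0=1-\text{load}$ lies in $\mathcal E$. Here $\delta(s)$ is $m(s)$ minus the expected number of empty cells receiving $s$. Similarly, the loads of any signed measure on completions with total mass zero lie in $\mathcal E$.

A *site* is an empty cell, or a pair $(x,x+d)$ of empty cells with $d\in D$. Given $F\in\mathcal E$, define for each site $W$
$$h_W(s)=F_{\rm row}(r,s)+F_{\rm col}(j,s)-\frac{\delta(s)}n\quad\text{if }W\text{ is the cell }(r,j),$$
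$$h_W(a,b)=F_d(a,b)-\frac{\delta(a)+\delta(b)}n\quad\text{if }W=(x,x+d).$$
Each $h_W$ sums to zero in each of its variables. For a completion $f$, put
$$g_W(f)=h_W(f|_W)-\mathbb E_{\mu_0}\big[h_W\mid f\text{ outside }W\big].$$
The conditional expectation is an average over all but an $O(\varepsilon)$-proportion of the values, so it is $O(\varepsilon\|F\|_\infty)$. Let $\Lambda F\in\mathcal E$ be the load function of the signed measure $\mu_0\sum_Wg_W$. The map $\Lambda$ is linear.

**Claim 2.** $\|\Lambda F-F\|_\infty=O(\varepsilon\|F\|_\infty)$.

We may assume $\|F\|_\infty=1$. The contribution of a site $W$ to the load on a slot $u$ vanishes unless $W$ meets $u$. If it does, we evaluate the contribution by Claim 1. If $W$ contains a cell outside $u$, then summing over the symbol in that cell cancels the main term.

For an available row resource $(r,s)$, we therefore obtain
$$\Lambda F(r,s)=\frac1n\sum_j\Big(F_{\rm row}(r,s)+F_{\rm col}(j,s)-\frac{\delta(s)}n\Big)+O(\varepsilon)=F_{\rm row}(r,s)+O(\varepsilon).$$
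Column resources are treated in the same way.

Now let $(a,b)\in H_d$ be available. Slots with one empty cell contribute $O(\varepsilon)$ in total. For a slot $(x,x+d)$ with two empty cells, the main terms come from the slot itself and from its two cells. Summed over all such slots, they give respectively
$$F_d(a,b)-\frac{\delta(a)+\delta(b)}n,\qquad\frac{\delta(a)}n,\qquad\frac{\delta(b)}n,$$
up to an error $O(\varepsilon)$. This proves Claim 2.

For small $\varepsilon$, it follows that $\Lambda$ is invertible on $\mathcal E$ and its inverse has norm at most 2. Take $F=\Lambda^{-1}F_0$. Then all the functions $g_W$ are $O(\varepsilon)$.

Partition the sites into $T=O(1)$ classes so that any two sites in the same class are at distance more than $k$. For a class $\mathcal W$, put
$$\mu_{\mathcal W}=\mu_0\prod_{W\in\mathcal W}(1+Tg_W).$$
Each factor lies in $[0,2]$ if $\varepsilon$ is small. Given the cells outside the sites of $\mathcal W$, these sites are independent under $\mu_0$. Each factor depends on only one of them and has conditional mean 1. Hence $\mu_{\mathcal W}$ is a probability measure, and its marginal on a set $U$ is affected only by the factors of sites meeting $U$.

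Let $\mu$ be the average of the $\mu_{\mathcal W}$. Each slot meets at most one site of each class, so passing from $\mu_0$ to $\mu$ changes the loads by exactly $\Lambda F=F_0$. This gives (1). An assignment to $U$ has $\mu_0$-probability at most $(2/n)^{|U|}$, and at most $|U|$ sites of each class meet $U$. This gives (2). ∎

### 6.2. Rounding

Fix $\varepsilon=\varepsilon(k)$ small enough for Lemmas 5.3 and 6.1. Tiles now have size $O(1)$.

**Lemma 6.2.** *There is $\beta=\beta(k)\in(0,1)$ such that every $\varepsilon$-sparse filling extends to a proper filling with at most $n^{1-\beta}$ unused resources at each vertex of each resource graph.*

**Proof.** The empty cells of an open slot lie in a single tile. Sample a completion from $\mu$. We need two estimates, both of which follow from Lemma 6.1(2).

*First, for distinct resources $e,e'$, the expected number of tiles using both is $O(1/n)$.* Consider slots $u,u'$ of one tile which could use them. There are three cases.

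- They contain just one empty cell between them. Then two lines of that cell are prescribed. As $P$ is strongly proper, at most one empty cell has two given lines. So there are $O(1)$ choices, each of probability $O(1/n)$.
- Otherwise, suppose one of them contains just one empty cell. Then there are $O(n)$ choices, and at least two symbols are prescribed.
- Each contains two empty cells. Then there are $O(n^2)$ choices, and at least three symbols are prescribed.

*Second, call a tile bad if it uses some resource twice. A given tile is bad with probability $O(1/n)$. The probability that it is bad and also has a given symbol in a given cell is $O(1/n^2)$.* Indeed, two slots using the same resource involve at least two empty cells, since adjacent cells receive distinct symbols. The symbol in each of these cells must equal that in another specified cell.

Now let $N=n^2$. For each tile, sample $N$ independent assignments from its marginal under $\mu$, and discard the bad ones. Each remaining sample gives a hyperedge, consisting of the tile and the resources used. Pad the hyperedges with private dummy vertices to obtain a simple $O(1)$-uniform hypergraph $\mathcal H$.

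Each tile has degree at most $N$, and each resource has expected degree at most $N$. By the first estimate, two resources have expected codegree $O(n)$. The same holds for a tile and a resource. So with high probability all degrees are at most $\Delta=N+n^{3/2}$ and all codegrees are $O(n)$.

Let $v$ be a vertex of a resource graph which is not a border line. Let $a(v)\ge n/2$ be the number of available resources at $v$. Let $\omega_v$ assign to each hyperedge its number of resources at $v$. By Lemma 6.1(1) and the second estimate, $\mathbb E\,\omega_v(\mathcal H)=N(a(v)-O(1))$. So with high probability $\omega_v(\mathcal H)=Na(v)-O(n^2)$ for all $v$.

Apply Theorem 3.2 with $\delta=1/4$, and fill the tiles according to the resulting matching. The filling is proper. For a suitable $\beta=\beta(k)$, it uses at least $a(v)-n^{1-\beta}$ of the available resources at each $v$. ∎

## 7. Proof of Theorem 1.2

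Take $\beta$ from Lemma 6.2, and put $\eta=n^{-\beta}$ and $\alpha=\beta/(8(K+1))$. Thus
$$\eta^{1/4}=o(p^{K+1}).\tag{7.1}$$

Construct the spare patches, the sets $X_0,X_1$ and the absorber by Lemmas 5.1 and 5.2. Extend this filling by Lemma 5.3, and then by Lemma 6.2. We obtain a proper filling with at most $\eta n$ unused resources at each vertex. None of these lies in $X$. By Observation 3.1(1), each line belongs to at most $\eta n$ empty cells, and $0\le m(s)\le\eta n$ for each symbol $s$.

In the next three steps we *borrow* resources from $X_0$. This means that we use them although the absorber already does. No resource will be borrowed twice.

**Step 1: filling the empty cells.** Fill them one at a time. Always choose a symbol $s$ which has been chosen fewer than $\sqrt\eta\,n$ times in this step, and for which all resources $[\ell,s]$ of the cell lie in $X_0$ and have not been borrowed. Borrow these resources.

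The first condition excludes at most $\sqrt\eta\,n$ symbols. It also keeps the degrees of the borrowed resources at $O(\sqrt\eta\,n)$. So (S3) and (7.1) show that a choice always exists.

**Step 2: covering the unused resources.** Treat these one at a time, writing each as $[\ell,s]$. Choose a spare patch for $\ell$ and $s$ as in (S4) such that:

- its centre has not yet been changed;
- none of the resources $[\ell',s]$, for its lines $\ell'\ne\ell$, has been borrowed;
- each of its marks other than $\ell$ belongs to fewer than $\sqrt\eta\,n$ changed patches.

Change its centre to $s$, and borrow these resources $[\ell',s]$. The resources of $X_1$ which its centre used are now *freed*.

There are $O(\eta n^2)$ changes, and each $\ell$ and each $s$ is requested $O(\eta n)$ times. Hence each mark belongs to $O(\sqrt\eta\,n)$ changed patches, and the borrowed resources still have degrees $O(\sqrt\eta\,n)$. Also, only $O(\sqrt\eta\,n)$ marks reach the threshold in the third condition.

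By (S1), the patches with mark $\ell$ have no other mark in common. So the three conditions exclude $O(\sqrt\eta\,n)$ of them. By (S4) and (7.1), a choice always exists.

**Step 3: correcting the numbers of symbols.** Every symbol now occurs $n+O(\sqrt\eta\,n)$ times. While some symbol $s_0$ occurs more than $n$ times, choose a symbol $s$ which occurs fewer than $n$ times. Apply (S4) with mark $s_0$, and change a spare centre from $s_0$ to $s$. This borrows $K$ resources and frees $K$ resources.

We choose the patch as in Step 2, but with threshold $\eta^{1/4}n$ in the third condition. There are $O(\sqrt\eta\,n^2)$ changes, and each symbol is removed or inserted $O(\sqrt\eta\,n)$ times. So the same count excludes $O(\eta^{1/4}n)$ patches at each stage, and (7.1) again provides a choice.

**Step 4: absorbing.** All cells are now filled and every symbol occurs $n$ times. Let $X_0'\subseteq X_0$ be the set of borrowed resources, and let $X_1'\subseteq X_1$ be the set of freed ones. The resources in $X_0'$ are used twice, those in $X_1'$ are unused, and all others are used once.

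By Observation 3.1(2), $X_0'$ and $X_1'$ have the same degrees in each resource graph. So
$$Y=(X_0\setminus X_0')\cup X_1'$$
has the same degrees as $X_0$. By (A2), we can refill the centres of the absorber so that it uses $Y$ instead of $X_0$. Every resource is then used exactly once. This is a proper filling of all cells, as required. ∎
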